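\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,shuffle}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\spe}{sp}
\def\Q{\mathbf Q}
\def\CL{\mathcal L}
\def\CD{\mathcal D}
\def\CC{\mathcal C}
\def\bn{\mathbf n}
\def\be{\mathbf e}
\def\bj{\mathbf j}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conj}{Conjecture}

\title{The depth of multiple Nielsen polylogarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Goncharov conjectured that the depth of a combination of multiple polylogarithms can be read off from its iterated truncated cobrackets. We prove this, in every weight and every depth, for linear combinations of the functions $\Li_{1,\dots,1,n_1,\dots,n_m}(1,\dots,1,x_1,\dots,x_m)$ with $n_2,\dots,n_m\geq2$, in any number $m$ of independent variables. Along the way we find a basis adapted to the depth filtration and the exact depth of each of these functions. For instance, $\Li_{1,3,2,\dots,2}(1,x_1,\dots,x_{k-1})$, of weight $2k$, has depth $k-1$ for all $k\geq 2$.
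\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background}
A multiple polylogarithm with $d$ indices can sometimes be rewritten, modulo products, using functions with fewer indices. Goncharov's depth conjecture \cite[Conjecture 7.6]{Go} predicts exactly when this happens: the only obstruction should be an iterate of the cobracket, taken modulo weight one. The obstruction is easy to compute. The difficulty is to produce the identity once the obstruction vanishes.

Gangl \cite{Ga} settled the first essential case, in weight~4, by writing $I_{3,1}(V(x,y),z)$ in terms of $\Li_4$, where $V(x,y)$ is the five term relation. Goncharov and Rudenko \cite{GR} explained this identity in the course of their proof of Zagier's conjecture on $\zeta_F(4)$. Rudenko \cite{Ru} proved that in weight $n\geq 2$ depth $\lfloor n/2\rfloor$ always suffices. The case of weight~6 and depth~3 is due to Matveiakin and Rudenko \cite{MR} together with Charlton \cite{Ch}. Over quadratically closed fields, Charlton, Gangl, Radchenko and Rudenko \cite{CGRR} showed that every possible value of the obstruction occurs.

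Much of the difficulty in Charlton's proof lies in the functions having an argument equal to~$1$. The simplest of these are the Nielsen polylogarithms $\Li_{1,\dots,1,n_1}(1,\dots,1,x)$. Charlton, Gangl and Radchenko \cite{CGR} proved that in weight $n$ they have depth at most $\lfloor (n+1)/3\rfloor$.

\subsection{Our results}
We study the analogues in several variables,
\begin{equation}\label{defN}
N_{r;\bn}=\Li_{\underbrace{\scriptstyle 1,\dots,1}_{r},n_1,\dots,n_m}(\underbrace{1,\dots,1}_{r},x_1,\dots,x_m),
\qquad r\geq0,\quad n_1\geq1,\quad n_2,\dots,n_m\geq2,
\end{equation}
which we call \emph{multiple Nielsen polylogarithms}. Theorem~\ref{main} proves Goncharov's conjecture for their linear combinations, with no restriction on the weight, the depth or $m$. The answer is governed by the number
\begin{equation}\label{deflambda}
\lambda(\bn)=\lfloor n_1/2\rfloor+\lceil n_2/2\rceil+\dots+\lceil n_m/2\rceil .
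\end{equation}
For example, $N_{r;\bn}$ has depth smaller than its number of indices $m+r$ if and only if $\lambda(\bn)<m+r$. Corollary~\ref{exact} gives its exact depth. In particular, in each even weight $2k$ we obtain functions of $k-1$ variables whose depth drops from $k$ to $k-1$, beyond Rudenko's bound. As far as we know, these reductions are new for $k\geq4$.

This falls short of the full conjecture. We do not prove the analogue of Gangl's five term identity in weight~5, or in weight $2k$ and depth $k\geq4$. The latter requires a reduction of $\Li_{k;1,\dots,1}(1,x_1,\dots,x_{k-1})$, which we obtain for all $k$ only after symmetrisation (Proposition~\ref{sym}).

\smallskip
{\bf Structure of the paper.} In \S2 we recall the properties of correlators that we need, and extract from Rudenko's theorem a supply of depth reductions (Proposition~\ref{loops}). In \S3 we encode the functions \eqref{defN} by monomials and change to a basis in which these reductions give an upper bound for the depth. Four components of the cobracket turn out to act on this basis by shifting its indices, and this shows that the bound is sharp. The appendix lists the case of two variables in weight~6.

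\bigskip
{\bf Conventions.} \emph{Polylogarithms.} We put
$$\Li_{n_1,\dots,n_d}(z_1,\dots,z_d)=\sum_{0<k_1<\dots<k_d}\frac{z_1^{k_1}\cdots z_d^{k_d}}{k_1^{n_1}\cdots k_d^{n_d}}.$$
The variant $\Li_{n_0;n_1,\dots,n_d}$ has $n_0$ further zeros at the start of its iterated integral, so that $n_0=0$ gives the series above.

\smallskip
\emph{Level of approximation.} All coefficients are rational. The field $K$ is always a field of rational functions over $\Q$, and a \emph{variable} is one of its free generators. We write $\CL=\CL(K)$ for the Lie coalgebra of formal multiple polylogarithms of $K$ (see \cite[\S2]{MR}), divided by its part of weight one. Thus products and logarithms are zero, and the cobracket $\delta$ of $\CL$ is the truncated one.

\smallskip
\emph{Shorthands.} Inside a correlator, $y^k$ stands for $k$ consecutive entries equal to $y$. For a multi-index we write $|\be|=e_1+\dots+e_m$.

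\bigskip
{\bf Acknowledgements.} All our depth reductions rest on Rudenko's theorem on quadrangular polylogarithms \cite{Ru}, in the form given by Matveiakin and Rudenko \cite{MR}. The one-variable bound of \cite{CGR} was the model for our main result.

\section{Depth reductions in arbitrary weight}
\subsection{Correlators}
The weight $n$ part $\CL_n$ is spanned by Goncharov's correlators $\Cor(y_0,\dots,y_n)$, $y_i\in K$. We use the following standard facts (see \cite[\S2]{GR}, \cite[\S2]{MR}).

\begin{enumerate}
\item[(a)] A correlator is invariant under cyclic shifts of its entries and under affine maps of $K$. It vanishes if all its entries but at most one coincide, and it is alternating in weight~2. We have $\Cor(1,0^{n-1},z)=-\Li_n(z)$. For $n\geq2$ this is non-zero if $z$ is non-constant, and $\Cor(1,1,0,0)=-\Li_3(1)$ is non-zero as well.

\item[(b)] With $q_i=z_1\cdots z_i$,
\begin{align*}
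(-1)^d\Li_{n_0;n_1,\dots,n_d}(z_1,\dots,z_d)={}&\Cor(0^{n_0},1,0^{n_1-1},q_1,\dots,q_{d-1},0^{n_d-1},q_d)\\
&-\Cor(0^{n_0},1,0^{n_1-1},q_1,\dots,q_{d-1},0^{n_d-1},0).
\end{align*}

\item[(c)] The cobracket is
$$\delta\Cor(y_0,\dots,y_n)=\sum_{\rm cyc}\ \sum_{i=1}^{n-1}\Cor(y_0,\dots,y_i)\wedge\Cor(y_0,y_{i+1},\dots,y_n).$$

\item[(d)] For $t_0\in K\cup\{\infty\}$ there is a morphism of Lie coalgebras $\spe_{t\to t_0}\colon\CL(K(t))\to\CL(K)$. To evaluate it on a correlator whose entries are not all equal, apply an affine map making the values of the entries at $t_0$ finite and not all equal, and then put $t=t_0$.

\item[(e)] For $n\geq 2$, every linear relation among the elements $\Cor(y_1,\dots,y_n,t)$ of $\CL(K(t))$, $y_i\in K$, is a combination of shuffle relations on the words $y_1\cdots y_n$. (This is read off from the symbol.)
\end{enumerate}

For a linear form $\varphi$ on $\CL_a$, extended by zero to the other weights, let $\partial_\varphi\colon\CL\to\CL$ be $\delta$ followed by $\alpha\wedge\beta\mapsto\varphi(\alpha)\beta-\varphi(\beta)\alpha$. Call a string of cyclically consecutive entries of a word $W$ an \emph{arc}. If $\Cor(W)$ has weight greater than $a$, then (c) becomes
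\begin{equation}\label{arcs}
\partial_\varphi\Cor(W)=\sum_{A}\varphi\big(\Cor(A)\big)\,\big(\Cor(W_A')-\Cor(W_A'')\big).
\end{equation}
Here $A$ runs over the arcs with $a+1$ entries, and $W'_A$ and $W''_A$ arise from $W$ on replacing $A$ by its first and by its last entry, respectively.

\subsection{The two filtrations}
Let $\CD_d\subset\CL$ be the span of the $\Li_{n_0;n_1,\dots,n_k}(z_1,\dots,z_k)$ with $k\leq d$ and $z_i\in K^\times$, and put $\CD_0=0$. The \emph{depth} of $X$ is the least $d$ with $X\in\CD_d$. Further put
$$\CC_0=0,\qquad \CC_d=\{X\in\CL\mid \partial_\varphi X\in\CC_{d-1}\text{ for all }\varphi\}.$$
So $\CC_d$ is the kernel of the $d$-th iterate of $\delta$.

\begin{conj}[Goncharov]\label{conj}
$\CD_d=\CC_d$ for all $d$.
\end{conj}

One inclusion is well known.

\begin{lem}\label{easy}
The space $\CD_d$ is spanned by the correlators with at most $d+1$ non-zero entries, and $\CD_d\subset\CC_d$. Both filtrations are preserved by the maps $\spe_{t\to t_0}$.
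\end{lem}

\begin{proof}
The first statement follows from (a) and (b) by induction on $d$. An arc contributing to \eqref{arcs} has at least two non-zero entries, so $\partial_\varphi\CD_d\subset\CD_{d-1}$, and the inclusion follows by induction. Entries that are equal stay equal under specialisation and can then be translated to $0$, so $\CD_d$ is preserved. The spaces $\CC_d$ are preserved by every morphism of Lie coalgebras.
\end{proof}

For a variable $t$ we abbreviate $\sigma_t=\spe_{t\to\infty}$. Consider a correlator whose entries are variables or $0$. If $t$ does not occur in it, $\sigma_t$ fixes it. If $t$ does occur, $\sigma_t$ turns it into a \emph{constant}, by which we mean a correlator with entries in $\{0,1\}$. This constant is zero if $t$ occurs exactly once.

\begin{lem}\label{sep}
Let $u,p_1,\dots,p_m$ be distinct variables. Let $X$ be a linear combination of correlators with entries in $\{0,u,p_1,\dots,p_m\}$, none of which contains any $p_i$ twice. Let $X_J$ be the sum of the terms whose set of non-zero entries is $J$. If $X\in\CC_d$ and $J$ contains some $p_i$, then $X_J\in\CC_d$.
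\end{lem}

\begin{proof}
For $t=u,p_1,\dots,p_m$, in this order, apply $1-\sigma_t$ if $t\in J$ and $\sigma_t$ otherwise. Constants can arise only in the first step, and a later factor $1-\sigma_{p_i}$ removes them. What is left is $X_J$, and Lemma~\ref{easy} applies.
\end{proof}

\subsection{Quadrangular polylogarithms}
The following is the depth bound for quadrangular polylogarithms of \cite{Ru}, written in terms of correlators as in \cite{MR}.

\begin{thm}[Rudenko]\label{rud}
Let $t_0,\dots,t_{2d+1}$ be distinct variables. Then
$$\sum(-1)^{\#\{k\,\mid\, i_k\ {\rm even}\}}\Cor(t_{i_0},\dots,t_{i_n})\in\CD_d .$$
The sum runs over the sequences $0\leq i_0\leq\dots\leq i_n\leq2d+1$ which contain no even number twice and which meet each of the pairs $\{2j,2j+1\}$, $0\leq j\leq d$.
\end{thm}

We need it in a form without signs.

\begin{prop}\label{loops}
Let $y_0,\dots,y_{2d+1}\in K\cup\{\infty\}$. Suppose that $y_i$ is finite for even $i$, and that the finite $y_i$ are not all equal. Then
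$$\sum\Cor\big(y_0,y_1^{k_0},y_2,y_3^{k_1},\dots,y_{2d},y_{2d+1}^{k_d}\big)\in\CD_d .$$
The sum runs over $k_0+\dots+k_d=n-d$, where $k_j\geq1$ if $y_{2j+1}$ is finite and $k_j=0$ otherwise.
\end{prop}

\begin{proof}
Start from the sum in Theorem~\ref{rud}. For $i=2d+1,\dots,1,0$, in this order, apply $\sigma_{t_i}$ if $y_i=\infty$ and $1-\sigma_{t_i}$ otherwise. Up to constants, these operators retain exactly the terms which contain the $t_i$ with $y_i$ finite and no other $t_i$. The last operator $1-\sigma_{t_0}$ removes the constants and creates no new ones, as $t_0$ is never repeated. All remaining terms have the sign $(-1)^{d+1}$. Now specialise the remaining $t_i$ to $y_i$. Since the finite $y_i$ are not all equal, this is plain substitution. By Lemma~\ref{easy} we never leave $\CD_d$.
\end{proof}

\section{Multiple Nielsen polylogarithms}
\subsection{A polynomial model}
Fix distinct variables $u,p_1,\dots,p_m$, with $m\geq1$. From now on $\be$ denotes a multi-index with $e_1\geq0$ and $e_2,\dots,e_m\geq1$. For an integer $M$ put
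$$F_M(Z^\be)=\Cor\big(u^{r+1},0^{e_1},p_1,0^{e_2},p_2,\dots,0^{e_m},p_m\big),\qquad r=M-|\be|,$$
if $r\geq0$, and $F_M(Z^\be)=0$ if $r<0$. This extends to a linear map from $Z_2\cdots Z_m\,\Q[[Z_1,\dots,Z_m]]$ to $\CL_{M+m}$.

We now change the basis. Put $h(Z)=Z^2/(1-Z)$ and
$$a_e(Z)=\frac{Z^e}{(1-Z)^{\lfloor e/2\rfloor}},\qquad b_e(Z)=\frac{Z^e}{(1-Z)^{\lceil e/2\rceil}},\qquad
\ell_\be=a_{e_1}(Z_1)\,b_{e_2}(Z_2)\cdots b_{e_m}(Z_m).$$
These series satisfy
\begin{equation}\label{rec}
a_0=1,\qquad a_1=Z,\qquad a_{e+2}=h\,a_e,\qquad b_{e+1}=\frac{Z}{1-Z}\,a_e .
\end{equation}
As $\ell_\be$ equals $Z^\be$ plus terms of higher degree, the $\ell_\be$ with $|\be|\leq M$ form a basis modulo degree $>M$. To such an $\be$ we attach the numbers
$$r=M-|\be|,\qquad \kappa(\be)=\lceil e_1/2\rceil+\sum_{i\geq2}\lfloor e_i/2\rfloor,\qquad d_M(\be)=m+\min\big(r,\kappa(\be)-1\big).$$

\subsection{The upper bound}
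\begin{prop}\label{upper}
$F_M(\ell_\be)$ has depth at most $d_M(\be)$.
\end{prop}

\begin{proof}
Each term of $F_M(\ell_\be)$ has at most $m+r+1$ non-zero entries, so the depth is at most $m+r$.

For the other bound, let $W_1$ consist of $e_1$ zeros, followed by $\infty$ if $e_1$ is odd. For $i\geq2$, let $W_i$ consist of $e_i$ zeros, followed by $\infty$ if $e_i$ is even. Consider the sequence
$$(y_0,y_1,\dots)=(p_m,u,W_1,p_1,W_2,\dots,p_{m-1},W_m).$$
The length of $W_1$ is $2\lceil e_1/2\rceil$ and that of $W_i$ is $2\lfloor e_i/2\rfloor+1$. Hence the sequence has length $2(m+\kappa(\be))$, all $p_i$ stand at even places, and $u$ and all $\infty$ stand at odd places. The number of zeros at odd places is $\lfloor e_1/2\rfloor$ in $W_1$ and $\lceil e_i/2\rceil$ in $W_i$.

Form the sum of Proposition~\ref{loops} in weight $M+m$. A zero of $W_i$ at an even place contributes the factor $Z_i$. One at an odd place may be repeated and contributes $Z_i/(1-Z_i)$. The entry $u$ is repeated so as to fill up the weight. So the sum is $F_M(\ell_\be)$, and its depth is at most $m+\kappa(\be)-1$.
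\end{proof}

\subsection{The lower bound}
\begin{prop}\label{lower}
Let $f=\sum_{|\be|\leq M}c_\be\ell_\be$ and $d\geq0$. If $F_M(f)\in\CC_d$, then $c_\be=0$ whenever $d_M(\be)>d$.
\end{prop}

\begin{proof}
We use induction on $d$, for all $m$, all $M$ and all choices of the variables at once.

Let $d=0$. Order the letters so that $u$ is the smallest. The word $u^{r+1}0^{e_1}p_1\cdots p_{m-1}0^{e_m}$ is then a Lyndon word, except possibly when $m=1$ and $e_1=0$. Lyndon words are linearly independent modulo shuffles \cite{Ra}. By (e) with $t=p_m$, the equation $F_M(f)=0$ therefore forces all $c_\be$ to vanish, apart from the coefficient of $\ell_0=1$ when $m=1$. For that index $d_M(\be)=0$, so there is nothing to prove.

Now let $d\geq1$. By Proposition~\ref{upper} and Lemma~\ref{easy} we may discard the terms with $d_M(\be)\leq d$, and we have to show that what remains of $f$ is zero. In each of the four steps below we apply an operator $\partial_\varphi$ and take one part $X_J$ of the result. By Lemma~\ref{sep}, this part lies in $\CC_{d-1}$.

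\smallskip
\emph{Step 1: the terms with $e_1\geq2$ and $r\geq1$.} Let $\varphi$ be $\sigma_{p_1}\cdots\sigma_{p_m}$ followed by a linear form on $\CL_3$ with value $1$ on $\Cor(u,u,0,0)$. It vanishes on every arc containing some $p_i$. The block of $u$'s is preceded by $p_m$, so the other arcs have the shape $u^i0^{4-i}$, and by (a) only $(u,u,0,0)$ contributes to \eqref{arcs}. It changes $u^{r+1}0^{e_1}$ into $u^r0^{e_1-2}$ minus $u^{r-1}0^{e_1-1}$.

Hence the part of $\partial_\varphi F_M(Z^\be)$ with $J=\{u,p_1,\dots,p_m\}$ is $F_{M-3}(Z^\be/h(Z_1))$ if $e_1\geq2$, and zero otherwise. By \eqref{rec},
$$\sum_{e_1\geq2,\ r\geq1}c_\be\,F_{M-3}\big(\ell_{(e_1-2,e_2,\dots,e_m)}\big)\in\CC_{d-1}.$$
Both $r$ and $\kappa$ have dropped by one, and so has $d_M(\be)$. By induction these $c_\be$ vanish.

If $m=1$, every other index has $r=0$ or $\kappa\leq1$. Then $d_M(\be)\leq1$, so the term was discarded and we are done. From here on $m\geq2$.

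\smallskip
\emph{Step 2: the terms with $e_1=1$ and $r\geq1$.} For $a\geq1$ let $\varphi_a$ be $\sigma_{p_2}\cdots\sigma_{p_m}$ followed by a linear form on $\CL_{a+1}$ with value $1$ on $\Cor(u,0^a,p_1)$. It vanishes on every arc containing one of $p_2,\dots,p_m$. For $a=1$ the only contributing arcs are $(u,0,p_1)$, with value $1$, and $(u,p_1,0)$, with value $-1$. Writing $Y=(p_2,0^{e_3},\dots,p_m)$ and using $e_2\geq1$, we get
\begin{equation}\label{two}
\partial_{\varphi_1}F_M(Z^\be)=\begin{cases}
\Cor(u^{r},0^{e_2},Y)-\Cor(u^{r+1},0^{e_2-1},Y)&\text{if }e_1=0,\\
\Cor(u^{r+1},0^{e_2},Y)-\Cor(u^{r},p_1,0^{e_2},Y)&\text{if }e_1=1,\\
0&\text{if }e_1\geq2.
\end{cases}
\end{equation}
The part with $J=\{u,p_1,\dots,p_m\}$ gives
$$\sum_{e_1=1,\ r\geq1}c_\be\,F_{M-2}\big(\ell_{(0,e_2,\dots,e_m)}\big)\in\CC_{d-1}.$$
Again $r$ and $\kappa$ have dropped by one, so these $c_\be$ vanish by induction.

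\smallskip
\emph{Step 3: the terms with $e_1\geq1$ and $r=0$.} For these terms $F_M(\ell_\be)=F_M(Z^\be)$, while all other terms still present in $f$ are free of $Z_1$. Apply $\partial_{\varphi_a}$ and take $J=\{p_1,\dots,p_m\}$.

A contributing arc must contain the whole block of $u$'s and cannot contain $p_m$. So it begins with the first $u$, and it must be replaced by its last entry. It cannot run past $p_1$, since $p_1$ has to survive. By (a), the arcs $(u^{r+1},p_1)$ and $(u,0^i)$ give zero. This leaves only $(u,0^a,p_1)$, and we obtain
$$\sum_{e_1=a,\ r=0}c_\be\,\Cor(p_1,0^{e_2},p_2,\dots,0^{e_m},p_m)\in\CC_{d-1}.$$
These correlators are the basis elements with index $(e_2,\dots,e_m)$ for the parameters $m-1$ and $M-a$, with $p_1$ in the role of $u$. Both the old and the new index have $r=0$ and $\kappa\geq1$, because $e_1,e_2\geq1$. Thus $d_M(\be)$ has dropped from $m$ to $m-1$, and these $c_\be$ vanish by induction.

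\smallskip
\emph{Step 4: the terms with $e_1=0$.} These are all that is left of $f$. Let $F'$ be the analogue of $F$ for the variables $u,p_2,\dots,p_m$ and $Z_2,\dots,Z_m$. By \eqref{two}, the part of $\partial_{\varphi_1}F_M(f)$ with $J=\{u,p_2,\dots,p_m\}$ is $-F'_{M-1}\big(f\cdot(1-Z_2)/Z_2\big)$. The last identity in \eqref{rec} now gives
$$\sum_{e_1=0}c_\be\,F'_{M-1}\big(\ell_{(e_2-1,e_3,\dots,e_m)}\big)\in\CC_{d-1}.$$
This time $r$ is unchanged, and so is $\kappa$, as $\lceil(e_2-1)/2\rceil=\lfloor e_2/2\rfloor$. But $m$ has dropped by one, so the remaining $c_\be$ vanish by induction.
\end{proof}

\subsection{Goncharov's conjecture for multiple Nielsen polylogarithms}
We translate back to the functions \eqref{defN}, with $K=\Q(x_1,\dots,x_m)$. Put $w_1=\lfloor(n_1-1)/2\rfloor$ and $w_i=\lfloor n_i/2\rfloor$ for $i\geq2$, and define
$$G_{r;\bn}=\sum_{\substack{j_1,\dots,j_m\geq0\\ |\bj|\leq r}}\binom{-w_1}{j_1}\cdots\binom{-w_m}{j_m}\,N_{r-|\bj|;\,\bn+\bj}.$$
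This substitution is unitriangular, so the $G_{r;\bn}$ and the $N_{r;\bn}$ of a given weight span the same space. Recall $\lambda(\bn)$ from \eqref{deflambda}.

\begin{thm}\label{main}
Conjecture~\ref{conj} holds on the span of the multiple Nielsen polylogarithms. More precisely, let $m\geq1$ and $d\geq0$, and let $X=\sum c_{r;\bn}G_{r;\bn}$ be a rational linear combination of fixed weight $n\geq2$. The following are equivalent:
\begin{enumerate}
\item $X$ has depth at most $d$;
\item the $d$-th iterated truncated cobracket of $X$ vanishes;
\item $c_{r;\bn}=0$ whenever $\min\big(m+r,\lambda(\bn)\big)>d$.
\end{enumerate}
\end{thm}

\begin{proof}
Adjoin a variable $u$ and put $p_i=ux_1\cdots x_i$. Because of the specialisation $u\to1$, conditions (1) and (2) mean the same over $K$ and over $K(u)=\Q(u,p_1,\dots,p_m)$. Put $M=n-m$ and $e_i=n_i-1$. Then $r=M-|\be|$ and $\lambda(\bn)=m+\kappa(\be)-1$, so $d_M(\be)=\min(m+r,\lambda(\bn))$.

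By (a) and (b), the operator $1-\spe_{p_m\to0}$ sends $F_M(Z^\be)$ to $(-1)^{m+r}N_{r;\bn}$. Since $\ell_\be=Z^\be\prod_i(1-Z_i)^{-w_i}$, it sends $F_M(\ell_\be)$ to $(-1)^{m+r}G_{r;\bn}$. The operator $1-\sigma_{p_m}$ reverses this, as $p_m$ occurs exactly once in $F_M(Z^\be)$. Both operators preserve both filtrations. Hence (3)$\Rightarrow$(1) is Proposition~\ref{upper}, (1)$\Rightarrow$(2) is Lemma~\ref{easy}, and (2)$\Rightarrow$(3) is Proposition~\ref{lower}.
\end{proof}

\begin{cor}\label{exact}
The depth of $N_{r;\bn}$ equals
$$\max_\bj\ \min\big(m+r-|\bj|,\ \lambda(\bn+\bj)\big),$$
where $|\bj|\leq r$, $\ 0\leq j_1\leq\max(n_1-2,0)$, and $0\leq j_i\leq n_i-1$ for $i\geq2$. In particular it is less than $m+r$ if and only if $\lambda(\bn)<m+r$.
\end{cor}

\begin{proof}
By Theorem~\ref{main} we only need to know which $\ell_{\be+\bj}$ occur in $Z^\be$. Write $Z^e=\sum_{j\geq0}(-1)^j\gamma_{e,j}\,a_{e+j}$. For $e\geq2$ we have $Z^e=h\,(Z^{e-2}-Z^{e-1})$, so \eqref{rec} gives $\gamma_{e,j}=\gamma_{e-2,j}+\gamma_{e-1,j-1}$, with $\gamma_{e,-1}=0$. Starting from $Z^0=a_0$ and $Z^1=a_1$, we find that $\gamma_{e,j}$ is positive for $0\leq j\leq\max(e-1,0)$ and zero otherwise. For $e\geq1$ we also have
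$$Z^e=\frac Z{1-Z}\cdot\frac{Z^{e+1}}h=\sum_{j=0}^{e}(-1)^j\gamma_{e+1,j}\,b_{e+j}.$$
Multiplying these expansions gives the stated range of $\bj$.
\end{proof}

\begin{rem}\rm
\begin{enumerate}
\item For $r=1$, $m=k-1$ and $\bn=(3,2,\dots,2)$ we have $\lambda(\bn)=k-1$. So
$$\Li_{1,3,2,\dots,2}(1,x_1,\dots,x_{k-1}),$$
which has weight $2k$ and $k$ indices, has depth exactly $k-1$. If the $3$ is moved to any later place, then $\lambda(\bn)=k$ and the depth is exactly $k$.
\item Since $3\min(m+r,\lambda(\bn))\leq m+r+2\lambda(\bn)\leq n+2m-1$, every $N_{r;\bn}$ of weight $n$ has depth at most $\lfloor(n+2m-1)/3\rfloor$. For $m=1$ this is the bound of \cite{CGR}.
\item The reductions take place over $K$, so all their arguments are rational functions of $x_1,\dots,x_m$.
\end{enumerate}
\end{rem}

\subsection{Towards Gangl's identity in weight $2k$}
In weight $2k$ the role of $I_{3,1}$ is played by
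$$[z_1,\dots,z_k]=\Li_{k;1,\dots,1}(z_1,\dots,z_k)\quad\bmod\ \CD_{k-1}.$$
Conjecture~\ref{conj} predicts that this symbol satisfies the five term relation in each argument. It predicts in particular that $[1,x_1,\dots,x_{k-1}]=0$, which Charlton \cite{Ch} proved for $k=3$. Proposition~\ref{loops} gives part of this for every $k$.

\begin{prop}\label{sym}
For $k\geq2$ and $\varepsilon\in\{0,1\}$ we have
$$\sum_{\substack{0\leq i\leq k-1\\ i\equiv\varepsilon\ (2)}}[x_1,\dots,x_i,1,x_{i+1},\dots,x_{k-1}]=0 .$$
Consequently $\sum_{\pi\in\Sigma_{k-1}}[1,x_{\pi(1)},\dots,x_{\pi(k-1)}]=0$.
\end{prop}

\begin{proof}
Put $q_i=x_1\cdots x_i$. Apply Proposition~\ref{loops} with $d=k-1$ and $n=2k$ to the sequence $(0^k,q_0,\dots,q_{k-1})$ and to its cyclic shift by one place. In each term exactly one entry is doubled. Doubling a zero gives an element of $\CD_{k-1}$. Doubling $q_i$ gives $(-1)^k[x_1,\dots,x_i,1,x_{i+1},\dots,x_{k-1}]$, by (b). This proves the first claim.

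By the quasi-shuffle relations \cite{Ru}, the symbol $[\,\cdot\,]$ vanishes on shuffle products. Any such symbol satisfies
$$[x_1,\dots,x_i,1,x_{i+1},\dots,x_{k-1}]=(-1)^i\,[1,(x_i,\dots,x_1)\shuffle(x_{i+1},\dots,x_{k-1})].$$
The difference of the two sums in the first claim is therefore a sum of $2^{k-1}$ terms $[1,x_{\pi(1)},\dots,x_{\pi(k-1)}]$, each with coefficient $+1$. Now symmetrise.
\end{proof}

\noindent\emph{Caveat:} We have not been able to remove the symmetrisation. Theorem~\ref{main} does not apply here, because Steps~2--4 in the proof of Proposition~\ref{lower} need the indices $n_2,\dots,n_m$ to be at least~$2$.

\section{Appendix}
\subsection{Two variables in weight 6}
There are ten functions $N_{r;n_1,n_2}$ of weight~6. Theorem~\ref{main} and Corollary~\ref{exact} give the following depths.

\begin{center}
\begin{tabular}{l|c|c|c}
$(r;n_1,n_2)$ & $\lambda$ & depth of $G$ & depth of $N$\\ \hline
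$(0;1,5),\ (0;2,4),\ (0;3,3),\ (0;4,2)$ & 3 & 2 & 2\\
$(1;1,4),\ (1;3,2)$ & 2 & 2 & 2\\
$(1;2,3)$ & 3 & 3 & 3\\
$(2;1,3)$ & 2 & 2 & 2\\
$(2;2,2)$ & 2 & 2 & 3\\
$(3;1,2)$ & 1 & 1 & 2
\end{tabular}
\end{center}

\smallskip
Thus, up to a scalar, exactly one combination of the ten functions can be expressed by $\Li_6$ modulo products, namely
$$\Li_{1,1,1,1,2}(1,1,1,x,y)-\Li_{1,1,1,3}(1,1,x,y)+\Li_{1,1,4}(1,x,y)-\Li_{1,5}(x,y).$$
The functions $\Li_{1,1,2,2}(1,1,x,y)$ and $\Li_{1,2,3}(1,x,y)$ both have depth~3, and their difference has depth~2.

\end{document}
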